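\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\mL}{\mathscr L}
\newcommand{\ve}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\no}{\noindent}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Kotani theory for matrix potentials with absolutely continuous
spectrum of arbitrary multiplicity}
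\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\no
We study Schr\"odinger and difference operators on the line with bounded,
stationary, ergodic, real symmetric $N\times N$ potentials. Kotani and Simon
proved that absolutely continuous spectrum of the maximal multiplicity $2N$
forces the potential to be deterministic. We treat an arbitrary multiplicity
$2j$. 1) For almost every past of the potential and every non-real energy we
construct a Lagrangian plane which meets the Weyl planes of almost all
possible futures in dimension at least $j$. 2) For difference operators, and
for alloy type perturbations of periodic Schr\"odinger operators, we find a
non-random $j$-dimensional subspace on which the past predicts the next value
of the potential without error. The dimension $j$ is optimal. 3) If a
potential on a strip is non-deterministic of full rank, then all Lyapunov
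exponents are positive at almost every energy and there is no absolutely
continuous spectrum. No independence, Markov or mixing property is assumed.
4) Kotani's theorem is extended to scalar difference operators of any order.
\end{abstract}

\section{Introduction}

The theory of periodic systems was founded by Lyapunov, Krein, Gel'fand and
Lidskii, see \cite{YS}. Chelkak and Korotyaev \cite{CK} and Korotyaev
\cite{K1} extended to such systems the conformal mapping of Marchenko and
Ostrovskii \cite{MO}, see also \cite{BBK}, \cite{K2}. The imaginary part of
their averaged quasimomentum is the mean of the Lyapunov exponents, so it
vanishes only on the spectrum of maximal multiplicity. Accordingly, the
estimates of the potential by the gaps in \cite{K1} and the Borg theorems in
\cite{CGHL}, \cite{K1} assume that the multiplicity is maximal. A matrix
operator usually has spectrum of smaller multiplicity as well, and one would
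like to know what such spectrum says about the potential. We study this
question for stationary ergodic potentials. This class contains the periodic
potentials and is the natural setting for rigidity theorems of Borg type.

We first describe the scalar case. The operator $-y''+V(x)y$ with a stationary
ergodic potential has one non-negative Lyapunov exponent $\gamma$, and the set
$\{E\in\R:\gamma(E)=0\}$ is an essential support of its absolutely continuous
(a.c.) spectrum. Kotani \cite{Ko1} proved that on this set the two Weyl
functions satisfy the reflectionless identity
$m_+(E+i0)=-\overline{m_-(E+i0)}$ almost everywhere. If the set has positive
measure, then $m_-$ determines $m_+$. Hence the potential is
\emph{deterministic}: its past determines its future. Thus a
non-deterministic potential has no a.c.\ spectrum. The discrete version is due
to Simon \cite{S}. For further developments see \cite{Ko2}, \cite{R}.

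For $N\times N$ potentials there are $N$ exponents
$\gamma_1\ge\dots\ge\gamma_N\ge0$. Kotani and Simon \cite{KS} showed that the
a.c.\ spectrum has multiplicity $2j$ where exactly $j$ of them vanish. They
proved determinism in the case $j=N$, see also \cite{L}. This gives
$\gamma_1>0$ for non-deterministic potentials, whereas the absence of a.c.\
spectrum requires $\gamma_N>0$. The latter inequality has been obtained from
the theory of products of random matrices. See Goldsheid and Margulis
\cite{GM} and Macera and Sodin \cite{MS} for independent potentials on a
strip, Bougerol \cite{Bg} for Markov products, and Boumaza and Stolz
\cite{BS}, \cite{B} for continuous models with particular constant
backgrounds. We know of no version of Kotani's determinism theorem for
$0<j<N$. The scalar argument fails here, since $m_-$ need not determine $m_+$,
even when a.c.\ spectrum is present. In this paper we prove such a version.

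Let $\Omega=\mathcal A^{\Z}$, where $\mathcal A$ is a standard Borel space.
Let $(S\omega)_n=\omega_{n+1}$, and let $\PP$ be an $S$-invariant ergodic
probability measure with expectation $\EE$. Denote by $\cF_n$ the
$\sigma$-algebra generated by $\omega_l$, $l<n$, and by $\PP_n^\omega$ the
regular conditional probability given $\cF_n$. Thus $\PP_0^\omega$ describes
the possible futures of the past of $\omega$.

\medskip
{\bf Definition.} {\it A family of operators $H=H(\omega)$ is admissible if it
has one of the following two forms.

\no I) $Hy=-y''+V(x,\omega)y$ in $L^2(\R)^N$. Here $V$ is a bounded measurable
function with values in the real symmetric matrices,
$V(x+1,\omega)=V(x,S\omega)$, and $V(x,\cdot)$ is $\cF_0$-measurable for
$x<0$.

\no II) $(Hy)_n=A^Ty_{n-1}+W_ny_n+Ay_{n+1}$ in $\ell^2(\Z)^N$. Here $A$ is a
constant real invertible matrix, and $W_n=W(\omega_n)$, where $W$ is a bounded
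measurable function with values in the real symmetric matrices.}
\medskip

The Cauchy data $(q_n,p_n)\in\C^{2N}$ of a solution of $Hy=\lambda y$ at
$n\in\Z$ are $(y(n),y'(n))$ in case I and $(y_{n-1},-Ay_n)$ in case II. The
bilinear form
$$
[(q,p),(\wt q,\wt p)]=q^T\wt p-p^T\wt q
$$
evaluated on the data of two solutions does not depend on $n$. A
\emph{Lagrangian plane} is an $N$-dimensional complex subspace on which this
form vanishes. These planes form a projective variety $\mL$.

The monodromy matrix $M(\lambda,\omega)$ takes the data at $0$ to the data at
$1$. It is entire in $\lambda$, symplectic, real for real $\lambda$, and
$\cF_1$-measurable. The products
$M(\lambda,S^{n-1}\omega)\cdots M(\lambda,\omega)$ have the Lyapunov exponents
$\pm\gamma_1(\lambda),\dots,\pm\gamma_N(\lambda)$, where
$\gamma_1\ge\dots\ge\gamma_N\ge0$. Put
$$
Z_j=\{E\in\R:\ \text{exactly $j$ of the numbers }
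\gamma_1(E),\dots,\gamma_N(E)\text{ vanish}\}.
$$
Almost surely $Z_j$ is an essential support of the a.c.\ spectrum of
multiplicity $2j$, see \cite{KS} and Sect.~2. We write $|Z_j|$ for its
Lebesgue measure.

Fix $\lambda_0$ such that $H(\omega)\ge\lambda_0$ for all $\omega$. For
$\lambda\in\C\setminus[\lambda_0,\infty)$ the data at $0$ of the solutions
which are square summable at $+\infty$ form the \emph{Weyl plane}
$$
\Lambda(\lambda,\omega)=\{(q,m(\lambda,\omega)q):q\in\C^N\}\in\mL .
$$
The Weyl matrix $m$ is symmetric and analytic in $\lambda$, and $\Im m>0$ in
$\C_+$. Our first result is a substitute for the reflectionless identity.

\begin{theorem}\label{T1}
Let $H$ be admissible and let $|Z_j|>0$ for some $j\ge1$. Then for almost
every $\omega$ and every $\lambda\in\C\setminus[\lambda_0,\infty)$ there is a
plane $\Pi\in\mL$ such that
\begin{equation}\label{1.1}
\dim\big(\Pi\cap\Lambda(\lambda,\wt\omega)\big)\ge j
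\qquad\text{for $\PP_0^\omega$-almost every }\wt\omega .
\end{equation}
\end{theorem}

\no{\bf Remark.} 1) For $j=N$ the theorem says that the past determines $m$.
This is the result of \cite{KS}.

\no 2) In general, \eqref{1.1} confines the Weyl matrices of all possible
futures to one determinantal variety. Hence a.c.\ spectrum can be excluded on
the whole real line by examining a single energy outside the spectrum.

\medskip
We now turn \eqref{1.1} into a statement about the potential. In the rest of
the Introduction $\omega_n=W_n$ is a bounded stationary ergodic sequence of
real symmetric $N\times N$ matrices.

\medskip
{\bf Definition.} {\it A subspace $U\subset\C^N$ is predictable if, for all
$u,u'\in U$, the random variable $u^TW_0u'$ coincides almost surely with a
function of $W_{-1},W_{-2},\dots$}
\medskip

{\bf 1. The Schr\"odinger operator.} Let $V_0$ be a bounded 1-periodic real
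symmetric $N\times N$ potential. Let $f\ge0$ be a bounded scalar function with
compact support, $f\ne0$. After a translation we may assume that
$\min\supp f=0$. Consider
\begin{equation}\label{1.2}
Hy=-y''+Vy,\qquad V(x)=V_0(x)+\sum_{n\in\Z}f(x-n)W_n,\qquad
V^0=\EE\int_0^1V(x)\,dx .
\end{equation}

\begin{theorem}\label{T2}
Let $H$ be given by \eqref{1.2} and let $|Z_j|>0$. Then there is a predictable
subspace of dimension $j$ which is invariant under $V^0$.

In particular, $\gamma_N>0$ almost everywhere on $\R$, and almost surely $H$
has no a.c.\ spectrum, in each of the following cases.

\no i) $W_n=\diag(w_{n,1},\dots,w_{n,N})$, and no non-trivial linear
combination of $w_{0,1},\dots,w_{0,N}$ is almost surely a function of the
past.

\no ii) $W_n=w_nD$, where $w_n$ is a non-deterministic scalar sequence and
$D\ge0$ is a constant matrix, the eigenvalues of $V^0$ are simple, and no
eigenvector of $V^0$ lies in $\ker D$.
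\end{theorem}

\no{\bf Remark.} 1) Thus an arbitrarily weak perturbation of type i) destroys
the a.c.\ spectrum of every periodic operator $-y''+V_0y$, in the bands of all
multiplicities. Independent Bernoulli variables $w_{n,i}$ are an example. In
ii) the matrix $D$ may have rank one.

\no 2) If the eigenvalues of $V^0$ are simple, then the predictable subspace
is spanned by $j$ real eigenvectors of $V^0$.

\medskip
{\bf 2. The difference operators.} Here we assume that $A$ is unipotent, that
is, all its eigenvalues are equal to $1$.

\begin{theorem}\label{T3}
Let $(Hy)_n=A^Ty_{n-1}+W_ny_n+Ay_{n+1}$, where $A$ is unipotent, and let
$|Z_j|>0$. Then there is a predictable subspace of dimension $j$ which is
invariant under $A^T$. If $A=I$, then it can be chosen invariant under
$\EE W_0$.
\end{theorem}

The Schr\"odinger operator on the strip $\Z\times\{1,\dots,N\}$ corresponds to
$A=I$ and $W_n=\Delta+\diag(v_{n,1},\dots,v_{n,N})$. Here $\Delta_{ik}=1$ if
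$|i-k|=1$, and $\Delta_{ik}=0$ otherwise.

\begin{corollary}\label{C1}
Suppose that the operator on the strip has a.c.\ spectrum. Then
$\sum_iu_i^2v_{0,i}$ is almost surely a function of the past for some real
eigenvector $u$ of $\EE W_0$. Hence there is no a.c.\ spectrum in each of the
following cases.

\no i) No non-trivial linear combination of $v_{0,1},\dots,v_{0,N}$ is almost
surely a function of the past.

\no ii) The rows $(v_{n,i})_{n\in\Z}$ are independent of one another, and
either one boundary row or two adjacent rows are non-deterministic.
\end{corollary}

For scalar operators of higher order we obtain Kotani's theorem in its
original form.

\begin{corollary}\label{C2}
Let $(v(n))_{n\in\Z}$ be a bounded real stationary ergodic sequence, and let
$$
(Hy)(n)=\sum_{s=1}^ra_s\big(y(n+s)+y(n-s)\big)+v(n)y(n),\qquad a_s\in\R,\quad
a_r\ne0 .
$$
Assume that $v$ is ergodic under the shift by $r$, or that $r\ge2$ and
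$a_{r-1}\ne0$. If $v$ is non-deterministic, then almost surely $H$ has no
a.c.\ spectrum.
\end{corollary}

\no{\bf Remark.} 1) The dimension in Theorem \ref{T3} is optimal for every
$j$. Let $A=I$ and $W_n=0_j\oplus W_n'$, where the $W_n'$ are independent and
have a common density on the symmetric matrices of size $N-j$. All predictable
subspaces lie in $\C^j\oplus0$, and $Z_j$ contains almost all of $(-2,2)$.

\no 2) On a strip, non-determinism alone does not exclude a.c.\ spectrum. Let
$N=3$, let the outer rows be zero and let the middle row be arbitrary. Then
$H$ acts as the free operator on the multiples of $u=(1,0,-1)$. This is the
eigenvector of Corollary \ref{C1}.

\no 3) Corollary \ref{C2} needs some assumption excluding decoupling. For
$r=2$, $a_1=0$, choose one of the two sublattices at random, and put $v=0$ on
it and independent variables on the other.

\no 4) For independent potentials the methods of \cite{GM}, \cite{MS} give
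more, in particular simplicity of the Lyapunov spectrum. Our results concern
almost every energy, as in \cite{Ko1}, but they allow arbitrary correlations.

\no 5) We treat only real potentials. Also, we do not obtain an analogue of
Kotani's second theorem \cite{Ko2}, on aperiodic potentials taking finitely
many values, when these potentials are deterministic.

\medskip
The proof has three steps. At a real energy, the Weyl plane defines an
invariant section of a bundle of Siegel half-spaces. The monodromy matrices
act on this bundle by isometries, and so the section depends only on the past.
This is a simple case of the invariance principle of Ledrappier \cite{L} and
Avila and Viana \cite{AV}. A related reduction to the central bundle is used
for quasi-periodic operators by Ge and Jitomirskaya \cite{GJ}. The resulting
plane $\Pi$ is not known to depend analytically on the energy. The second step
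is the main new point: we eliminate $\Pi$ by comparing many futures of the
same past. This gives polynomial identities between their Weyl matrices, and
these identities extend to complex energies. Finally we let
$\lambda\to-\infty$, as in the local Borg--Marchenko theorems \cite{GKM}, and
average along a trajectory.

Sect.~2 relates the Weyl plane to the Lyapunov exponents. Sect.~3 contains the
first two steps and proves Theorem \ref{T1}. The remaining results are proved
in Sect.~4. An estimate for subharmonic functions is placed in the Appendix.

\section{The Lyapunov exponents}

Put $m_n=m(\lambda,S^n\omega)$. Let $\psi(\cdot,n)$ be the $N\times N$ matrix
solution with the data $(I,m_n)$ at $n$. Denote by $\Phi_n$ the $q$-component
of its data at $n+1$, and put $\Psi_n=\Phi_{n-1}\cdots\Phi_0$, $\Psi_0=I$.
Then $\psi(\cdot,0)=\psi(\cdot,n)\Psi_n$. In case II we have
\begin{equation}\label{2.1}
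\psi(l,n)=-G_{ln}A^T\quad(l\ge n),\qquad \Phi_n=-G_{nn}A^T,\qquad
m_n=AG_{nn}A^T,
\end{equation}
where $G$ is the resolvent at $\lambda$ of the restriction of $H$ to
$[n,\infty)$. In this case the symbol $\int_n^\infty$ will mean
$\sum_{l\ge n}$.

Let $y$ be a solution at the energy $E$ which is square summable at $+\infty$
and has the data $(q,p)$ at $0$. Green's formula gives
\begin{equation}\label{2.2}
\Im m_n=\Im\lambda\int_n^\infty\psi(\cdot,n)^*\psi(\cdot,n),\qquad
p-m_0q=(E-\lambda)\int_0^\infty\psi(\cdot,0)^Ty .
\end{equation}

Let $E\in Z_j$. By the Oseledets theorem, almost surely there is an invariant
splitting
$$
\C^{2N}=X^u\oplus X^c\oplus X^s,\qquad \dim X^u=\dim X^s=N-j,\quad
\dim X^c=2j,
$$
corresponding to the positive, zero and negative exponents. The three
subspaces are invariant under complex conjugation. The form $[\cdot,\cdot]$ is
conserved, so it vanishes on two Oseledets subspaces unless their exponents
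have sum zero. Hence the orthogonal complements with respect to this form are
\begin{equation}\label{2.3}
(X^u)^\perp=X^u\oplus X^c,\qquad (X^s)^\perp=X^s\oplus X^c .
\end{equation}
We also use the Hermitian form
$$
F(Y)=\frac1{2i}[\overline Y,Y]=\Im(q^*p),\qquad Y=(q,p).
$$

The next lemma is essentially due to Kotani and Simon \cite{KS}. We include
their argument, since our class of operators is somewhat larger.

\begin{lemma}\label{L1}
For almost every $E\in Z_j$ the following holds almost surely. The finite
limit $m=m(E+i0,\omega)$ exists and $\rank\Im m=j$. Its graph $\Lambda$
satisfies
$$
\Lambda=X^s\oplus\mathcal C,\qquad \mathcal C=\Lambda\cap X^c,\qquad
\dim\mathcal C=j,
$$
and $F$ is positive definite on $\mathcal C$.
\end{lemma}

\no{\bf Proof.} The limit exists for almost every $(E,\omega)$, since $m$ is a
Herglotz function. Put $\lambda=E+i\ve$. By the first identity in \eqref{2.2},
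the norm of $\psi(\cdot,0)$ on the right half-line is $O(\ve^{-1/2})$. The
second identity then gives $p-m(\lambda)q=O(\ve^{1/2})$ for $(q,p)\in X^s$.
Thus $X^s\subset\Lambda$. Since $\Lambda$ is Lagrangian,
$\Lambda\subset(X^s)^\perp$, and \eqref{2.3} yields the decomposition of
$\Lambda$.

On $\Lambda$ we have $F(q,mq)=q^*(\Im m)q\ge0$. The kernel of this form
contains $X^s$, because $\overline{X^s}=X^s\subset\Lambda$. Hence
$\rank\Im m\le j$. It remains to prove that $\rank\Im m\ge j$ for $j\ge1$.

Let $0<\ve\le1$, and let $\mu_{1,n}\ge\dots\ge\mu_{N,n}$ be the eigenvalues of
$Y_n=\Im m_n$. From \eqref{2.2} we obtain
\begin{equation}\label{2.4}
Y_n\ge\Phi_n^*(Y_{n+1}+c_0\ve)\Phi_n,
\end{equation}
where $c_0>0$ does not depend on $\ve,n,\omega$. In case II this is an
equality with $c_0=1$. In case I it follows from the estimate
$|y(n+1)|^2\le C\int_n^{n+1}|y|^2$ for solutions. For fixed $\lambda$ the
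matrices $m_n$ and $Y_n^{-1}$ are bounded uniformly in $n,\omega$.

Equip $\C^N$ at time $n$ with the norm $(q^*Y_nq)^{1/2}$. By \eqref{2.4}, the
norm of $\wedge^j\Phi_n$ is then at most $(1+c_0\ve/\mu_{j,n+1})^{-1/2}$. The
same estimate with $j=1$ shows that all $N$ exponents of $\Psi_n$ are
negative. So they are $-\gamma_1,\dots,-\gamma_N$, and the growth rate of
$\wedge^j\Psi_n$ equals $-s(\lambda)$, where
$s=\gamma_{N-j+1}+\dots+\gamma_N$. The ergodic theorem gives
\begin{equation}\label{2.5}
2s(E+i\ve)\ge\EE\log\Big(1+\frac{c_0\ve}{\mu_{j,0}}\Big)
\ge\EE\,\frac{c_0\ve}{\mu_{j,0}+c_0\ve}.
\end{equation}

Write $s=L_N-L_{N-j}$, where $L_i=\gamma_1+\dots+\gamma_i$ and $L_0=0$. Each
$L_i$ is non-negative and satisfies $L_i(\overline\lambda)=L_i(\lambda)$. It
is subharmonic in $\C$, being the decreasing limit, along $n=2^k$, of the
subharmonic functions
$$
\frac1n\,\EE\log\big|\wedge^i\big(M(\lambda,S^{n-1}\omega)\cdots
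M(\lambda,\omega)\big)\big| .
$$
Since $s=0$ on $Z_j$, Lemma \ref{LA} gives
$\liminf_{\ve\to0}s(E+i\ve)/\ve<\infty$ for almost every $E\in Z_j$. By
\eqref{2.5} and Fatou's lemma, $\mu_{j,0}(E+i0)>0$ almost surely. \qed

\medskip
The multiplicity of the a.c.\ spectrum of the operator on the right half-line
is $\rank\Im m(E+i0)$, see \cite{GT}. The proof of Lemma \ref{L1} applies to
the left half-line as well. The resolvents of $H$ and of the direct sum of the
two half-line operators differ by an operator of finite rank. Hence the a.c.\
spectrum of $H$ has multiplicity $2j$ almost everywhere on $Z_j$, as stated in
the Introduction.

\section{The Lagrangian planes}

Consider a real symplectic space of dimension $2j$, and those Lagrangian
planes in its complexification on which $F$ is positive definite. In a real
symplectic basis they are the graphs of the complex symmetric $j\times j$
matrices with positive definite imaginary part. These matrices form the Siegel
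half-space $\mathfrak S_j$. It is a complete separable metric space, and
$Sp(2j,\R)$ acts on it by isometries \cite{Si}.

\begin{lemma}\label{L2}
Let $j\ge1$. For almost every $E\in Z_j$ there is an $\cF_0$-measurable
function $\Pi_E:\Omega\to\mL$ such that almost surely
$\dim(\Pi_E(\omega)\cap\Lambda(E+i0,\omega))\ge j$.
\end{lemma}

\no{\bf Proof.} Fix $E$ as in Lemma \ref{L1}, and put
$\Pi_E=X^u\oplus\mathcal C$. By \eqref{2.3} this is a Lagrangian plane. It
meets $\Lambda$ in $\mathcal C$ and satisfies
$\Pi_E(S\omega)=M(E,\omega)\Pi_E(\omega)$. We have to show that it coincides
almost surely with an $\cF_0$-measurable function.

The subspace $X^u$ consists of the data of the solutions which decay
exponentially at $-\infty$. Hence it is $\cF_0$-measurable. The quotient
$(X^u)^\perp/X^u$ is the complexification of a real symplectic space of
dimension $2j$, and $F$ descends to it. Choose a real symplectic basis of the
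quotient as a Borel function of $X^u$. By Lemma \ref{L1}, in this basis
$\Pi_E/X^u$ is a point $\zeta(\omega)\in\mathfrak S_j$. The monodromy matrix
induces an $\cF_1$-measurable matrix $g(\omega)\in Sp(2j,\R)$, and
$\zeta(S\omega)=g(\omega)\zeta(\omega)$. Therefore
$$
\zeta(\omega)=g_n(\omega)\zeta(S^{-n}\omega),\qquad
g_n(\omega)=g(S^{-1}\omega)\cdots g(S^{-n}\omega),
$$
and $g_n$ is $\cF_0$-measurable.

The algebras $\cF_n$ generate the whole $\sigma$-algebra. So there are
$\cF_n$-measurable functions $\zeta_n$ which converge to $\zeta$ in
probability. The functions $g_n(\omega)\zeta_n(S^{-n}\omega)$ are
$\cF_0$-measurable. Since $g_n$ is an isometry,
$$
\operatorname{dist}\big(\zeta(\omega),\,g_n(\omega)\zeta_n(S^{-n}\omega)\big)
=\operatorname{dist}\big(\zeta(S^{-n}\omega),\,\zeta_n(S^{-n}\omega)\big).
$$
The right side tends to zero in probability, because $\PP$ is $S$-invariant.
Thus $\zeta$ is $\cF_0$-measurable up to a null set, and so is $\Pi_E$. \qed

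\medskip
\no{\bf Proof of Theorem \ref{T1}.} For a complex symmetric matrix $m$ put
$$
\mL(m)=\{\Pi\in\mL:\ \dim(\Pi\cap\operatorname{graph}m)\ge j\}.
$$
For $K\ge1$ let $\cX_K$ be the set of tuples $(m^1,\dots,m^K)$ such that
$\mL(m^1)\cap\dots\cap\mL(m^K)\ne\emptyset$. The condition $\Pi\in\mL(m)$ is
the vanishing of certain minors, so it is Zariski closed in $(\Pi,m)$. The
variety $\mL$ is projective. By the main theorem of elimination theory
\cite{Mu}, the projection of a Zariski closed set along a projective factor is
Zariski closed. Hence $\cX_K$ is the common zero set of finitely many
polynomials in the entries of $m^1,\dots,m^K$. Let $\mathcal Q$ be one of
them.

Consider the probability measure
$$
\PP^{(K)}=\int(\PP_0^\omega)^{\otimes K}\,d\PP(\omega)
$$
on $\Omega^K$. Under this measure the points $\omega^1,\dots,\omega^K$ have
the same past, and each of them has the law $\PP$. In particular
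$\Pi_E(\omega^1)=\dots=\Pi_E(\omega^K)$. Put
$$
\varphi(\lambda)=\mathcal Q\big(m(\lambda,\omega^1),\dots,
m(\lambda,\omega^K)\big).
$$
By Lemma \ref{L2}, for almost every $E\in Z_j$ we have $\varphi(E+i0)=0$ with
$\PP^{(K)}$-probability one. By Fubini's theorem, for $\PP^{(K)}$-almost every
tuple we have $\varphi(E+i0)=0$ almost everywhere on $Z_j$.

The entries of $m$ are linear combinations of scalar Herglotz functions. Hence
$\varphi$ is a quotient of two bounded analytic functions in $\C_+$. Such a
function is identically zero if its boundary values vanish on a set of
positive measure. Since $|Z_j|>0$, we obtain $\varphi=0$ in $\C_+$, and then
in $\C\setminus[\lambda_0,\infty)$ by analytic continuation.

Thus almost every $\omega$ has the following property. For all $K$ and for
$(\PP_0^\omega)^{\otimes K}$-almost all $(\omega^1,\dots,\omega^K)$,
$$
\big(m(\lambda,\omega^1),\dots,m(\lambda,\omega^K)\big)\in\cX_K
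\qquad\text{for all }\lambda\in\C\setminus[\lambda_0,\infty).
$$
Fix such an $\omega$ and any $\lambda$. Let $\Sigma$ be the support of the law
of $m(\lambda,\cdot)$ under $\PP_0^\omega$. Since $\cX_K$ is closed,
$\Sigma^K\subset\cX_K$ for every $K$. This means that any finitely many of the
compact sets $\mL(m)$, $m\in\Sigma$, have a common point. Hence all of them
have a common point $\Pi$, and it satisfies \eqref{1.1}. \qed

\section{Proof of Theorems \ref{T2} and \ref{T3}}

We treat the two operators together. Let $\kappa$ be a large parameter, and
put
$$
\begin{array}{lll}
\lambda=-\kappa^2/4, & B_n=\int_n^{n+1}V(x)\,dx,\quad A=I
& \text{for the operator \eqref{1.2}},\\[4pt]
\lambda=-\kappa, & B_n=W_n & \text{for the difference operator}.
\end{array}
$$
A tilde marks the quantities which correspond to a second sequence
$\wt\omega$. The constants $C$ and those in the symbols $O$ do not depend on
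$\kappa,n,\omega,\wt\omega$.

\begin{lemma}\label{L3}
There are non-zero real numbers $c=c(\kappa)$ and $\beta=\beta(\kappa)$,
tending to zero as $\kappa\to\infty$, such that
\begin{equation}\label{4.1}
\Phi_n=c\,\big(I-\kappa^{-1}B_n+O(\kappa^{-2})\big)A^T .
\end{equation}
If $n\ge0$ and $\wt W_l=W_l$ for all $l<n$, then
\begin{equation}\label{4.2}
m_n-\wt m_n=-\beta A\big(W_n-\wt W_n+O(\kappa^{-1})\big)A^T,
\end{equation}
\begin{equation}\label{4.3}
m_0-\wt m_0=\Psi_n^T(m_n-\wt m_n)\wt\Psi_n,\qquad
\wt\Psi_n=\big(I+O(\kappa^{-1})\big)\Psi_n .
\end{equation}
\end{lemma}

\no{\bf Proof.} For the difference operator the Neumann series gives
$G_{nn}=\kappa^{-1}I-\kappa^{-2}W_n+O(\kappa^{-3})$. Then \eqref{2.1} yields
\eqref{4.1} and \eqref{4.2} with $c=-\kappa^{-1}$ and $\beta=\kappa^{-2}$.

Consider the operator \eqref{1.2}. By the contraction principle, the equation
$$
b(x)=-\int_x^\infty e^{-\kappa(t-x)}\big(V(t)-b(t)^2\big)\,dt
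$$
has a solution with $\sup|b|=O(\kappa^{-1})$. It satisfies
$b'=V+\kappa b-b^2$. Therefore the solutions of $y'=(b-\kappa/2)y$ satisfy
$Hy=\lambda y$, and they decay at $+\infty$. Thus
$\psi(x,n)=e^{-\kappa(x-n)/2}\,\Xi(x)$, where $\Xi'=b\,\Xi$ and $\Xi(n)=I$.
Integrating the equation for $b$, we get
$$
\int_n^{n+1}b\,dx=-\kappa^{-1}B_n+O(\kappa^{-2}).
$$
This gives \eqref{4.1} with $c=e^{-\kappa/2}$. Next, Green's formula gives
$$
m_n-\wt m_n=-\int_n^\infty\psi(x,n)^T\big(V(x)-\wt V(x)\big)\wt\psi(x,n)\,dx .
$$
On $[n,n+1]$ we have $V-\wt V=f(x-n)(W_n-\wt W_n)$ and $\Xi=I+O(\kappa^{-1})$.
Since $f\ge0$, this interval contributes
$$
-\beta\big(W_n-\wt W_n+O(\kappa^{-1})\big),\qquad
\beta=\int_0^1f(x)e^{-\kappa x}\,dx .
$$
The rest of the integral is $O(e^{-\kappa})$, whereas
$\beta\ge e^{-\kappa/2}\int_0^{1/2}f$ and $\int_0^{1/2}f>0$. This proves
\eqref{4.2}.

We prove \eqref{4.3} in both cases, writing $V$ also for the discrete
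potential. The two equations coincide to the left of $n$. Hence the form
$[\cdot,\cdot]$ on the data of $\psi(\cdot,0)$ and $\wt\psi(\cdot,0)$ has the
same value at $0$ and at $n$. This is the first identity. Let $\wt G$ be the
resolvent of $\wt H$ on the right half-line with the boundary condition
$q_0=0$. Then
$$
\wt\psi(\cdot,0)-\psi(\cdot,0)
=-\wt G\,\mathbf 1_{[n,\infty)}(\wt V-V)\,\psi(\cdot,n)\Psi_n .
$$
The $L^2$ norm of $\psi(\cdot,n)$ on $[n,\infty)$ is $O(1)$, and the norm of
$\wt G$ from $L^2$ to $L^\infty$ is $O(\kappa^{-1})$. Taking the $q$-component
of the data at $n$, we obtain the second relation. \qed

\medskip
Introduce the prediction errors and their norms on a subspace $U\subset\C^N$:
$$
R_n=W_n-\EE(W_n\mid\cF_n),\qquad
|R|_U=\max\{|u^TRu'|:\ u,u'\in U,\ |u|=|u'|=1\}.
$$
The sequence $R_n$ is bounded, stationary and ergodic. A subspace $U$ is
predictable if and only if $|R_0|_U=0$ almost surely.

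\begin{lemma}\label{L4}
Let $|Z_j|>0$, $j\ge1$, and let $\PP(\Omega')=1$. Then there is
$\omega\in\Omega'$ with the following property. For every large integer
$\kappa$ there are $j$-dimensional subspaces $U_n\subset\C^N$, $n\ge0$, such
that
\begin{equation}\label{4.4}
U_{n+1}=A^T\big(I-\kappa^{-1}B_n+O(\kappa^{-2})\big)U_n,\qquad
\limsup_{n\to\infty}|R_n|_{U_n}\le\frac C\kappa .
\end{equation}
\end{lemma}

\no{\bf Proof.} We may assume that $R_n=W_n-\int\wt W_n\,d\PP_n^\omega(\wt\omega)$
on $\Omega'$ for all $n$. Choose $\omega^0$ which satisfies the conclusion of
Theorem \ref{T1}, and such that the measure $\mu=\PP_0^{\omega^0}$ has two
further properties: $\mu(\Omega')=1$, and the conditional probabilities of
$\mu$ given $\cF_n$, $n\ge0$, are $\PP_n^\omega$. Almost every $\omega^0$ will
do.

For each large integer $\kappa$ take the plane $\Pi$ from Theorem \ref{T1} and
write it as $\{(q,p):Pq+Qp=0\}$, where $P,Q$ are $N\times N$ matrices. Put
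$$
\cK(\omega)=\ker\big(P+Qm(\lambda,\omega)\big).
$$
By \eqref{1.1}, $\dim\cK(\omega)\ge j$ for $\mu$-almost every $\omega$. Let
$$
D_n(\omega)=\{\wt\omega:\ \wt W_l=W_l\text{ for }l<n,\quad
\dim\cK(\wt\omega)=\dim\cK(\omega)\}.
$$
Apply L\'evy's zero-one law for the measure $\mu$ to the finitely many events
$\{\dim\cK=d\}$. We obtain
\begin{equation}\label{4.5}
\PP_n^\omega(D_n(\omega))\to1\qquad\text{as }n\to\infty
\end{equation}
for $\mu$-almost every $\omega$. Fix $\omega\in\Omega'$ such that
$\dim\cK(\omega)\ge j$ and \eqref{4.5} hold for all large integers $\kappa$.

Now fix $\kappa$. Take a $j$-dimensional subspace $\cK_0\subset\cK(\omega)$
and put $U_n=A^T\Psi_n\cK_0$. The first relation in \eqref{4.4} follows from
\eqref{4.1}.

Let $v,v'\in\cK_0$ and $\wt\omega\in D_n(\omega)$. Lemma \ref{L3} gives
$$
|\Psi_n|\le(C|c|)^n,\qquad |\Psi_n^{-1}|\le(C/|c|)^n,\qquad
|m_0-\wt m_0|\le C|\Psi_n|^2 .
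$$
So the matrices $P+Qm_0$ and $P+Q\wt m_0$ are close for large $n$, and they
have the same rank. Hence the non-zero singular values of the second matrix
stay away from zero. It follows that there is $\wt v\in\cK(\wt\omega)$ with
$|\wt v-v'|\le C'|\Psi_n|^2|v'|$. Here $C'$ depends on $\omega$ and $\kappa$,
but not on $n$ or $\wt\omega$. Therefore
$$
|\Psi_n(\wt v-v')|\le C'|\Psi_n|^3|\Psi_n^{-1}|\,|\Psi_nv'|
\le C'(C^4c^2)^n|\Psi_nv'| .
$$
Since $\kappa$ is large, $C^4c^2<1$. Together with \eqref{4.3} this shows that
\begin{equation}\label{4.6}
|\wt\Psi_n\wt v-\Psi_nv'|\le C\kappa^{-1}|\Psi_nv'|
\qquad\text{for all }n\ge n_0(\omega,\kappa).
\end{equation}

The vectors $(v,m_0v)$ and $(\wt v,\wt m_0\wt v)$ lie in the Lagrangian plane
$\Pi$. Hence, by \eqref{4.3},
$$
0=v^T(m_0-\wt m_0)\wt v=(\Psi_nv)^T(m_n-\wt m_n)\,\wt\Psi_n\wt v .
$$
Substitute \eqref{4.2}, cancel $\beta$, and use \eqref{4.6}. For
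$u=A^T\Psi_nv$ and $u'=A^T\Psi_nv'$ we obtain
$$
|u^T(W_n-\wt W_n)u'|\le C\kappa^{-1}|u||u'|,\qquad
n\ge n_0,\quad \wt\omega\in D_n(\omega).
$$
Integrating with respect to $\PP_n^\omega$ and using \eqref{4.5}, we get the
second relation in \eqref{4.4}. \qed

\medskip
\no{\bf Proof of Theorems \ref{T2} and \ref{T3}.} We may assume that $j\ge1$.
The stationary ergodic sequence $\xi=(R_n,B_n)_{n\in\Z}$ takes values in a
compact sequence space $\Theta$. Let $\pi$ be its law and $\theta$ the shift
on $\Theta$. Let $\Omega'$ be the set of $\omega$ for which the measures
$\frac1L\sum_{n=0}^{L-1}\delta_{\theta^n\xi(\omega)}$ converge weakly to
$\pi$. It has full measure by the ergodic theorem. Take $\omega$ and $U_n$
from Lemma \ref{L4}.

Let $\mathcal G$ be the Grassmannian of $j$-dimensional subspaces of $\C^N$.
Let $\nu_\kappa$ be a weak limit point, as $L\to\infty$, of the measures
$$
\frac1L\sum_{n=0}^{L-1}\delta_{(\theta^n\xi,\,U_n)}
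\qquad\text{on }\Theta\times\mathcal G,
$$
and let $\nu$ be a weak limit point of $\nu_\kappa$ as $\kappa\to\infty$. The
first marginal of $\nu$ is $\pi$. By \eqref{4.4}, $\nu$ is invariant under the
map $(\xi,U)\mapsto(\theta\xi,A^TU)$, and
\begin{equation}\label{4.7}
\int|R_0|_U\,d\nu=0 .
\end{equation}

Denote the second marginal of $\nu$ by $\rho$. Since $A$ is unipotent, the
Pl\"ucker coordinates of $(A^T)^nU$ are polynomials in $n$. Hence $(A^T)^nU$
converges in $\mathcal G$ to a fixed point of $A^T$. By the Poincar\'e
recurrence theorem, $A^TU=U$ for $\rho$-almost every $U$. It follows that the
conditional law $\pi_U$ of $\xi$ given $U$ is $\theta$-invariant for
$\rho$-almost every $U$. We have $\pi=\int\pi_U\,d\rho$, and $\pi$ is ergodic.
Therefore $\pi_U=\pi$ almost everywhere, that is,
\begin{equation}\label{4.8}
\nu=\pi\times\rho .
\end{equation}
By \eqref{4.7} and \eqref{4.8}, $\rho$-almost every $U$ is predictable and
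invariant under $A^T$.

Now let $A=I$. Put $\overline B=\EE B_0$, which equals $V^0$ or $\EE W_0$. Let
$P_U$ be the orthogonal projection onto $U$, and put
$h(U)=\Tr(\overline BP_U)$. For a Hermitian matrix $B$, the derivative at
$t=0$ of the projection onto $(I+tB)U$ is $(I-P_U)BP_U+P_UB(I-P_U)$. Hence
\eqref{4.4} gives
$$
h(U_{n+1})-h(U_n)=-\frac2\kappa\,
\Re\Tr\big(\overline B(I-P_{U_n})B_nP_{U_n}\big)+O(\kappa^{-2}).
$$
Average over $0\le n<L$. The left side telescopes, and $h$ is bounded. So
$$
\int\Re\Tr\big(\overline B(I-P_U)B_0P_U\big)\,d\nu_\kappa=O(\kappa^{-1}).
$$
Letting $\kappa\to\infty$ and using \eqref{4.8}, we obtain
$$
\int\big\|(I-P_U)\overline BP_U\big\|_{HS}^2\,d\rho(U)=0 .
$$
Thus $\rho$-almost every $U$ is also invariant under $\overline B$. This
proves Theorem \ref{T3} and the first assertion of Theorem \ref{T2}.

Suppose that $\gamma_N=0$ on a set of positive measure. Then $|Z_j|>0$ for
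some $j\ge1$, and there is a non-zero predictable subspace $U$ invariant under
$V^0$. In case i) take $u\in U$, $u\ne0$. The real or the imaginary part of
$u^TW_0u=\sum u_i^2w_{0,i}$ is a non-trivial linear combination determined by
the past, which is excluded. In case ii), $U$ contains a real eigenvector $u$
of $V^0$, and $u^TDu>0$. Since $u^TW_0u=w_0\,u^TDu$, the past determines
$w_0$. By stationarity the sequence $w_n$ is deterministic, which is again
excluded. \qed

\medskip
\no{\bf Proof of Corollary \ref{C1}.} The matrix $\EE W_0$ is a Jacobi matrix.
Its eigenvalues are simple, and an eigenvector cannot vanish at an end point
or at two adjacent points. By Theorem \ref{T3}, some real eigenvector $u$
spans a predictable subspace. We have $u^TW_0u=u^T\Delta u+\sum u_i^2v_{0,i}$.
This gives the first assertion and i).

In case ii), the $i$-th diagonal entry of $R_0$ is the error of predicting
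$v_{0,i}$ from the past of its own row. These errors are independent. If
$\sigma_i^2$ are their variances, then
$0=\EE(u^TR_0u)^2=\sum u_i^4\sigma_i^2$. Thus $u_i=0$ for every
non-deterministic row, which contradicts the above property of $u$. \qed

\medskip
\no{\bf Proof of Corollary \ref{C2}.} Dividing $H$ by $a_r$, we may assume
that $a_r=1$. In the variables $y_n=(y(nr+1),\dots,y(nr+r))$ the operator has
the form II with $N=r$. The matrix $A$ is lower triangular,
$A_{ik}=a_{r+k-i}$ for $k\le i$, so it is unipotent. The diagonal entries of
$W_n$ are $v(nr+1),\dots,v(nr+r)$, and its other entries are constant. The
presence of a.c.\ spectrum is a shift-invariant event. Suppose that it has
probability one.

First let $v$ be ergodic under the shift by $r$. By Theorem \ref{T3} there is
$u\ne0$ such that $\sum_{i=1}^ru_i^2v(i)$ is a function of $v(l)$, $l\le0$.
Let $i$ be the last index with $u_i\ne0$. Then $v(i)$ is a function of $v(l)$,
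$l<i$. By stationarity $v$ is deterministic.

Now let $r\ge2$ and $a_{r-1}\ne0$. The law of $v$ is an average of at most $r$
distinct laws which are ergodic under the shift by $r$. Apply Theorem \ref{T3}
to each of them. The matrix $A^T$ is similar to a single Jordan block, with
the eigenvector $(1,0,\dots,0)$. Every non-zero invariant subspace contains
this vector. Hence, under each of these laws, $v(1)$ is a function of $v(l)$,
$l\le0$. By the ergodic theorem, the values $v(l)$, $l\le0$, also determine
which of the laws occurs. So $v$ is deterministic. \qed

\section{Appendix}

\begin{lemma}\label{LA}
Let $L\ge0$ be subharmonic in $\C$, and let $L(\overline\lambda)=L(\lambda)$.
Then for almost every $E\in\R$
$$
\int_0^r|L(E+i\ve)-L(E)|\,d\ve=O(r^2)\qquad\text{as }r\to0 .
$$
\end{lemma}

\no{\bf Proof.} In any disc centered at the origin, $L$ is the sum of a
harmonic function and the logarithmic potential of a finite positive measure
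$\tau$. For real $E$ inside the disc, the symmetry gives
$$
L(E+i\ve)-L(E)=\frac12\int\log\Big|1+\frac{\ve^2}{(E-w)^2}\Big|\,d\tau(w)
+O(\ve).
$$
For $z\in\C\setminus\{0\}$ we have
$$
\frac1r\int_0^r\Big|\log\Big|1+\frac{\ve^2}{z^2}\Big|\Big|\,d\ve
\le C\log\Big(1+\frac{r^2}{|z|^2}\Big).
$$
This is clear for $|z|\ge2r$. For $|z|<2r$ the positive part of the logarithm
obeys the bound pointwise. Its negative part has a bounded mean, since
$|1+\ve^2/z^2|\ge|1-\ve^2/|z|^2|$, while the right side is bounded below.

Let $\tau_1$ be the image of $\tau$ under $w\mapsto\Re w$. The function
$\log(1+r^2/t^2)$ is even, decreases in $|t|$ and has the integral $2\pi r$.
Hence
$$
\int\log\Big(1+\frac{r^2}{|E-w|^2}\Big)\,d\tau(w)
\le\int\log\Big(1+\frac{r^2}{(E-t)^2}\Big)\,d\tau_1(t)
\le2\pi r\,\tau_1^*(E),
$$
where $\tau_1^*$ is the Hardy--Littlewood maximal function of $\tau_1$. It is
finite almost everywhere, which proves the lemma. \qed

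\end{document}
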